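\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\eps}{\varepsilon}

\title{Shortest Vertex-Disjoint Few-Face Paths\\ in Planar Graphs and on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an undirected graph of complexity $n$, with nonnegative edge lengths, embedded on a surface of Euler genus $g$. Suppose that $k$ pairs of terminals lie on $p$ faces, and that $\ell$ of the pairs are consecutive on a face. We show that vertex-disjoint paths of least total length joining the pairs can be found in polynomial time when $g$, $p$, and $\ell$ are fixed, for arbitrary $k$. The exponent is $O(g+p+\ell)$. In particular, the problem is polynomial in planar graphs for every fixed $k$, wherever the terminals lie. If $\ell$ is unbounded, it is NP-hard already for one face of a planar graph.
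\end{abstract}

\section{Introduction}

In the \emph{shortest vertex-disjoint paths problem}, we are given a graph with nonnegative edge lengths and $k$ pairs $(s_1,t_1),\ldots,(s_k,t_k)$ of distinct vertices, the \emph{terminals}. We seek $k$ vertex-disjoint paths joining these pairs whose total length is least. (The individual paths need not be shortest paths.)

For fixed $k$, the existence of disjoint paths can be decided in polynomial time in undirected graphs~\cite{RS} and in directed planar graphs~\cite{Sch}. Much less is known about minimizing the length. Bj\"orklund and Husfeldt~\cite{BH} gave a randomized algorithm for $k=2$ in undirected graphs. The case $k=3$ is listed as open, even for planar graphs, by Pilipczuk et al.~\cite{PSW}. In planar graphs, polynomial algorithms are known for some positions of the terminals:
\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\item For arbitrary $k$, Colin de Verdi\`ere and Schrijver~\cite{CS} obtain $O(kn\log n)$ time, also in directed graphs, if all $s_i$ lie on one face and all $t_i$ on another. Borradaile et al.~\cite{BNZ} treat undirected graphs with the terminals on one face, in the order $s_1,t_1,\ldots,s_k,t_k$.
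\item For fixed $k$ and undirected graphs, following work of Kobayashi and Sommer~\cite{KS}, algebraic algorithms handle one face~\cite{DIKM}, one face plus one further terminal~\cite{KT}, and two faces carrying an odd number of terminals each~\cite{CD}.
\end{enumerate}

Colin de Verdi\`ere and Schrijver asked whether their theorem extends to a fixed number of faces, to surfaces of fixed genus, and to paths with both ends on the same face. We answer these questions for undirected graphs. Let each terminal be assigned to a corner of an incident face. A pair is \emph{consecutive} if its two terminals are on the same face and are neighbors in the cyclic order of the terminals of that face.

\begin{theorem}\label{main}
Let $G$ be an undirected graph with $n$ vertices and edges, cellularly embedded on a surface (orientable or not) of Euler genus $g$, with integer edge lengths in $[0,C]$. Let $k$ pairs of terminals lie on $p$ faces, $\ell$ of the pairs being consecutive. Then we can find vertex-disjoint paths of least total length joining the pairs, or decide that none exist, deterministically in $n^{O(g+p+\ell)}(\log C)^{O(1)}$ time.
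\end{theorem}

The exponent does not involve $k$. If each path is to join two distinct faces, then $\ell=0$; the configuration of~\cite{CS} is the case $g=0$, $p=2$. Since $p\le2k$ and $\ell\le k$, we also get:

\begin{corollary}
For arbitrarily placed terminals, the problem can be solved in $n^{O(g+k)}(\log C)^{O(1)}$ time. In particular, it is polynomial in undirected planar graphs for every fixed $k$.
\end{corollary}

The parameter $\ell$ cannot be dropped unless P${}={}$NP. This settles the one-face question of~\cite{CS}:

\begin{theorem}\label{hard}
The problem is NP-hard in undirected planar graphs with unit lengths and all terminals on the outer face.
\end{theorem}

We do not obtain Theorem~\ref{main} for directed graphs. For those, we only observe that recent flow algorithms remove the factor $k$ from the bound of~\cite{CS} when the lengths are small:

\begin{theorem}\label{dir}
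In a directed planar graph with polynomially bounded nonnegative integer lengths, with all $s_i$ on one face and all $t_i$ on another, the problem can be solved in $n^{1+o(1)}$ expected time.
\end{theorem}

Here is the plan of the proof of Theorem~\ref{main}. After some preparation (Section~\ref{prelim}), we enumerate the possible topological types of a solution, using the free-group flows of Schrijver~\cite{Sch}. Within one type, a solution amounts to placing the faces on the nodes of a tree (Section~\ref{flows}). Allowing faces inside the edges of the tree gives a convex problem. Its optimum is half-integral and leaves at most two candidates for each face (Section~\ref{relax}). This step adapts ideas of Nemhauser and Trotter~\cite{NT} and Hirai~\cite{Hir}.

What remains resembles the stable set problem. The key point is that, by an index count of Poincar\'e--Hopf type, this remaining problem has only $O(g+p+\ell)$ odd faces (Section~\ref{count}). We solve it as a shortest path problem (Section~\ref{round}), using the dual slack-vector method of Conforti et al.~\cite{CFHJW} and Morell et al.~\cite{MSW}. Fiorini, Kober, and McFarland~\cite{FKM} recently solved the stable set problem in embedded graphs with few disjoint odd faces; we prove directly the variant we need, with a linear exponent. Theorems~\ref{hard} and~\ref{dir} are proved in Sections~\ref{sechard} and~\ref{secdir}.

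\section{Preliminaries}\label{prelim}

Let $\Sigma$ be the surface and $\lambda$ the length function. Replacing $\lambda$ by $n\lambda+1$, we may assume that all lengths are positive.

Inside each of the $p$ faces we put a new vertex, a \emph{hub}, and join it to the terminals of that face by new edges, the \emph{spokes}. Call the resulting graph $D$. From now on, faces are faces of $D$. A face is \emph{pinned} if it is incident with a hub. An \emph{arc} is an oriented edge of the dual graph $D^*$.

Let $\Gamma$ be the free group on $\tau_1,\ldots,\tau_k$. Its Cayley tree $T$ has a \emph{node} for each $\gamma\in\Gamma$ and an edge oriented from $\gamma$ to $\gamma\tau_i$ for each $i$. We regard $T$ as a metric space with edges of length one and distance $d$. The group acts on $T$ by left multiplication. This action preserves distances and edge orientations, and no element other than $1$ fixes a point. We use three standard facts on trees:
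\begin{itemize}
\item The distance between two points moving at constant speeds along geodesics is a convex function of time.
\item Finitely many pairwise intersecting subtrees have a common point (the Helly property).
\item A finite subtree $S$ has a \emph{center} $o$, which is a node or the midpoint of an edge, and a radius $r$, such that $\max_{u\in S}d(w,u)=d(w,o)+r$ for all $w\in T$.
\end{itemize}

\section{Flows and placements}\label{flows}

A \emph{flow} assigns an element $\varphi(a)\in\Gamma$ to each arc, with $\varphi(a^{-1})=\varphi(a)^{-1}$, so that:
\begin{enumerate}
\item if $a$ crosses the spoke of $s_i$ or of $t_i$, then $\varphi(a)=\tau_i^{\pm1}$;
\item if $a_1,\ldots,a_m$ is the closed walk of $D^*$ around a vertex of $G$, then $\varphi(a_1)\cdots\varphi(a_m)=1$.
\end{enumerate}

Fix a flow. A \emph{placement} $x$ maps each face to a point of $T$, and each pinned face to $1$. It is \emph{integral} if it uses only nodes, and \emph{half-integral} if it uses only nodes and midpoints. If an edge of $D$ is crossed by the arc $a=(f,f')$, its \emph{stretch} is $d(x(f),\varphi(a)x(f'))$. The \emph{cost} of $x$ is the sum, over the edges of $G$, of length times stretch.

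Let $v$ be a vertex of $G$, and let $a_j=(f_{j-1},f_j)$, $j=1,\ldots,m$, be the walk around it. The \emph{trace} of $x$ at $v$ is the cyclic sequence of points $\varphi(a_1)\cdots\varphi(a_j)x(f_j)$. It is well defined up to reversal and the action of $\Gamma$. We call $x$ \emph{feasible} if all its traces have diameter at most one.

Given elements $\gamma_f\in\Gamma$, equal to $1$ on the pinned faces, we may replace $x(f)$ by $\gamma_fx(f)$ and $\varphi(f,f')$ by $\gamma_f\varphi(f,f')\gamma_{f'}^{-1}$. This \emph{change of coordinates} preserves stretches and traces.

\begin{lemma}\label{paths}
An integral feasible placement $x$, for any flow, yields vertex-disjoint paths joining the pairs, of total length at most $\cost(x)$.
\end{lemma}
\begin{proof}
Give an edge the color $i$ if an arc $a=(f,f')$ crossing it satisfies $x(f)^{-1}\varphi(a)x(f')=\tau_i^{\pm1}$. The colored edges are those of stretch one. Each trace lies on the two ends of one edge of $T$, so the colored edges at a vertex of $G$ have the same color and are even in number. The spokes of color $i$ are those of $s_i$ and $t_i$. Hence the edges of $G$ of color $i$ contain a path from $s_i$ to $t_i$, and these paths are vertex-disjoint.
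\end{proof}

\begin{proposition}\label{list}
In $n^{O(g+p+\ell)}$ time we can list flows, with values of length $O(n^2)$, with the following property. If the instance has a solution, then some listed flow has an integral feasible placement whose cost is the optimal length.
\end{proposition}
\begin{proof}
We use a tree--cotree decomposition. Take a spanning forest $F$ of $D^*$ with exactly one pinned face, the root, in each component. The edges of $G$ not crossed by $F$ form a connected spanning subgraph with $p$ faces, all disks. Split its edges into a spanning tree $S$ and a remainder $X$. By Euler's formula, $|X|=g+p-1$.

Remove a small disk around each hub. For $e\in X$, draw a curve $\alpha_e$ that crosses $e$ and, on both sides, follows $F$ to a root and ends on the boundary. These curves can be drawn disjointly, and they cut the surface into a disk $\Delta$.

Consider an optimal solution, extended along the spokes, and choose a positive side for each path. Let $\psi(a)=\tau_i^{\pm1}$ if $a$ crosses the $i$th path, with the sign given by the direction of crossing, and $\psi(a)=1$ otherwise. Then $\psi$ is a flow, and its constant placement $1$ is feasible, with cost the optimal length. Change coordinates by taking for $\gamma_f$ the product of $\psi$ along $F$ from the root to $f$. The new flow $\varphi$ equals $1$ on $F$, and its value across $e\in X$ is the word read along $\alpha_e$. Its values across $S$ follow from condition~2, by working inward from the leaves. So it suffices to enumerate the words along the curves $\alpha_e$ and the signs on the spokes.

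The paths cross each $\alpha_e$ at most $2n$ times and form disjoint chords in $\Delta$. As long as some chord has both ends on the same copy of a curve $\alpha_e$, push an innermost such chord across $\alpha_e$. This removes two crossings and does not change the words as elements of $\Gamma$.

We end with a non-crossing matching of $N=O(n^2)$ points on the boundary of $\Delta$. A chord joining two neighboring points either cuts off one of the $4|X|$ ends of the copies of the curves, or is the whole path of a consecutive pair. Written as a word of parentheses, the matching therefore has at most $2(4|X|+\ell)$ runs. So there are $n^{O(g+p+\ell)}$ choices for the crossing numbers and the matching. For each choice, we follow the chords from every $s_i$ to recover the words and signs, and we discard the choice if it does not describe $k$ curves joining the pairs.
\end{proof}

By these two results, it remains to find a cheapest integral feasible placement for a given flow $\varphi$ of the list.

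\section{Finding a half-integral placement}\label{relax}

A \emph{link} is a triple $(f,f',\gamma)$, and its \emph{span} in $x$ is $d(x(f),\gamma x(f'))$. Any two terms of a trace define a link. Feasibility says that these $O(n^2)$ links have span at most one, and the cost is a weighted sum of their spans. In this section we allow, more generally, any nonnegative integer weights and any polynomially bounded integer \emph{capacities} as upper bounds on these spans. We also add the links $(f,f,1)$, with capacity and weight zero. A placement is \emph{optimal} if it is cheapest among all feasible placements, integral or not.

Deleting the interior of an edge of $T$ leaves two \emph{half-trees} $h$ and $\bar h$. Let $B=(B_f)$ be a family of finite subtrees, with $B_f=\{1\}$ for pinned $f$. The linear program $L(B)$ has variables $y(f,h)\in[0,1]$ and the following constraints:
\begin{itemize}
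\item $y(f,h)+y(f,\bar h)=1$, and $y(f,h)=1$ if $B_f\subseteq h$;
\item $y(f,h)+y(f',h')\le1$ whenever a link $(f,f',\gamma)$ has capacity $c$ and $d(h,\gamma h')\ge c+1$.
\end{itemize}
Its objective, also denoted $\cost$, is obtained by replacing the span of $(f,f',\gamma)$ by $\frac12\sum_h|y(f,\gamma h)-y(f',h)|$. For each link, only the edges of the subtree spanned by $B_f\cup\gamma B_{f'}$ matter. Thus $L(B)$ has size polynomial in $n$, $\log C$, and the size of $B$, provided that $B$ is within polynomial distance of the node $1$.

If $x$ is a feasible placement with $x(f)\in B_f$ for all $f$, put
\[y_x(f,h)=\max\{0,\,1-d(x(f),h)\}.\]
This satisfies the constraints, by the triangle inequality, and $\cost(y_x)=\cost(x)$.

For $0<\theta<\frac12$, let $[y]_\theta$ be obtained by rounding the entries below $\theta$ to $0$, those above $1-\theta$ to $1$, and the others to $\frac12$. This map is nondecreasing and commutes with $y\mapsto1-y$, so it preserves the constraints. For uniformly random $\theta$ it preserves each entry in expectation. By monotonicity it also preserves each absolute difference in expectation, so
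\begin{equation}\label{avg}
\cost(y)=\mathbf{E}_\theta\,\cost([y]_\theta).
\end{equation}

\begin{lemma}\label{center}
From a solution $y$ of $L(B)$ we can compute a half-integral feasible placement within $B$ of cost at most $\cost(y)$.
\end{lemma}
\begin{proof}
By \eqref{avg} we may assume that $y$ is half-integral. The half-trees $h$ with $y(f,h)=1$ intersect pairwise, because of the link $(f,f,1)$. By the Helly property, their intersection is a nonempty subtree $S_f\subseteq B_f$, and a half-tree missing $S_f$ misses one of them. Hence $y(f,h)$ is $1$ if $h$ contains $S_f$, is $0$ if $h$ misses $S_f$, and is $\frac12$ otherwise. Place $f$ at the center of $S_f$.

Consider a link $(f,f',\gamma)$ of capacity $c$. Let $S=S_f$ and $S'=\gamma S_{f'}$ have centers $o,o'$ and radii $r,r'$. Let $P$ be the geodesic from $S'$ to a farthest node of $S$, and let $\rho$ be its length. Define $P'$ and $\rho'$ symmetrically. The property of centers gives $d(o,o')+r\le r'+\rho$ and $d(o,o')+r'\le r+\rho'$. Hence
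\[d(o,o')\le\tfrac12(\rho+\rho').\]
If $\rho\ge c+1$, the half-trees cut off at the two ends of $P$ are at distance $\rho$ and have values $1$ and at least $\frac12$, which violates a constraint. So $\rho\le c$, and likewise $\rho'\le c$; the capacity is respected. Finally, an edge of $P$ or $P'$ contributes at least $\frac12$ to the term replacing the span, and an edge of both contributes $1$. That term is thus at least $\frac12(\rho+\rho')$.
\end{proof}

In particular, the value of $L(B)$ is the least cost of a feasible placement within $B$.

\begin{proposition}\label{half}
In polynomial time we can find a half-integral optimal placement, or decide that no placement is feasible.
\end{proposition}
\begin{proof}
First suppose that we know a half-integral feasible placement $x$. Every arc defines a link, $D^*$ is connected, and some face is pinned. So any two feasible placements differ at each face by at most some $R=n^{O(1)}$. By Lemma~\ref{center}, a half-integral optimal placement $x^*$ exists.

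For each non-pinned $f$, let $B_f$ be spanned by the nodes within distance $\frac32$ of $x(f)$; it contains all points within distance $1$. Move each $x(f)$ a fraction $1/R$ of the way to $x^*(f)$. By convexity, this gives a feasible placement within $B$, and the excess of the cost over $\cost(x^*)$ is multiplied by at most $1-1/R$. Solving $L(B)$ and applying Lemma~\ref{center} gives a half-integral placement that is at least as good. Costs are multiples of $\frac12$, so $O(R\log(nC))$ such steps reach an optimum.

To get started, take the constant placement $1$ and raise the capacities until it is feasible. Then lower them again, one unit at a time. Before lowering the capacity of a link, minimize its span by the above method. If the minimum exceeds the new capacity, no placement is feasible.
\end{proof}

\begin{proposition}\label{persist}
Let $x$ be a half-integral optimal placement. If an integral feasible placement exists, then some cheapest one lies within distance $\frac12$ of $x$ at every face.
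\end{proposition}
\begin{proof}
Let $z$ be a cheapest integral feasible placement, and let $B$ contain $x$ and $z$. Let $z'(f)=x(f)$ if this is a node. Otherwise let $z'(f)$ be the end of the edge of $x(f)$ that is closer to $z(f)$. Put $y=\frac34y_x+\frac14y_z$.

For $\frac38<\theta<\frac12$ we have $[y]_\theta=y_{z'}$. So $z'$ is feasible, being the placement constructed from $y_{z'}$ in Lemma~\ref{center}. For all other $\theta$ we have $\cost([y]_\theta)\ge\cost(x)$. By \eqref{avg} and convexity,
\[\tfrac34\cost(x)+\tfrac14\cost(z')\le\cost(y)\le\tfrac34\cost(x)+\tfrac14\cost(z).\qedhere\]
\end{proof}

\section{Counting folds and passes}\label{count}

We return to the original lengths and unit capacities, and fix a half-integral optimal placement $x$. Change coordinates so that each $x(f)$ is either $1$ or the midpoint of an edge from $1$ to some $\tau_i$. These points lie in distinct orbits of a free action. So across an edge of stretch zero, $\varphi$ equals $1$ and $x$ does not change.

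Let $D_x$ be the subgraph of $D$ formed by the edges of positive stretch; it contains the spokes. The components of $\Sigma\setminus D_x$ are the \emph{plateaus}, and $x$ is constant on each of them. Consider a side of an edge of $D_x$, and let $a=(f,f')$ cross the edge from that side. The \emph{direction} of this side is the initial direction of the geodesic from $x(f)$ to $\varphi(a)x(f')$.

A corner of $D_x$ is a \emph{fold} if it is not at a hub and its two sides have the same direction. All other corners are \emph{passes}. Let $b(v)$ be the number of folds at a vertex $v$, and let $\pi(Q)$ be the number of passes in a plateau $Q$. Write $\chi(Q)$ for the Euler characteristic of $Q$; it is $1$ for a disk and at most $0$ otherwise. Put $\beta=2(g+p+\ell)$.

\begin{lemma}\label{index}
Every non-hub vertex $v$ of $D_x$ has $b(v)\ge2$. A plateau that is a disk has at least two passes, unless it has exactly one, located at a hub. Moreover, summing over the non-hub vertices and the plateaus,
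\[\sum_v\bigl(b(v)-2\bigr)+\sum_Q\max\{0,\,\pi(Q)-2\chi(Q)\}\le\beta .\]
\end{lemma}
\begin{proof}
Join the successive points of the trace at $v$ by geodesics. This gives a nonconstant closed walk in $T$, and the folds at $v$ are the places where it turns back. It does so at each leaf of its image, so $b(v)\ge2$.

Let $Q$ be a disk with $\pi(Q)\le1$. Along its boundary the direction can change only at a pass, so all its sides have the same direction. Suppose that $Q$ contains no pinned face, and move all its faces slightly in this direction. At a vertex inside $Q$, the whole trace moves together. At a vertex on its boundary, the points that move stay on the closed walk above. So no trace increases in diameter. But every boundary edge of $Q$ is an edge of $G$ and loses stretch, which contradicts optimality.

Thus $Q$ has a corner at a hub, and this is its only pass. The two sides of that corner have the same direction. They cannot be the two sides of one spoke, so they belong to the two spokes of a consecutive pair. Hence there are at most $2\ell$ such plateaus, and each has $\pi(Q)-2\chi(Q)=-1$. All other plateaus have $\pi(Q)-2\chi(Q)\ge0$.

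Let $D_x$ have $V$ vertices and $E$ edges. It has $2E$ corners, and $V-E+\sum_Q\chi(Q)=2-g$. Therefore
\[\sum_v\bigl(b(v)-2\bigr)+\sum_Q\bigl(\pi(Q)-2\chi(Q)\bigr)=2E-2(V-p)-2\sum_Q\chi(Q)=2g+2p-4,\]
and the inequality follows.
\end{proof}

We now give each side of each edge of $D_x$ a sign $\eps=\pm1$. We would like the two signs at a corner to be equal at a fold and opposite at a pass; a corner where this fails is \emph{bad}.
\begin{itemize}
\item In a plateau placed at a midpoint, the sign is $+1$ if the direction agrees with the orientation of the edge of $T$, and $-1$ otherwise. No corner is bad.
\item In a plateau placed at $1$, we follow each boundary walk and switch the sign at each pass. This leaves one bad pass on each walk with an odd number of passes, and no other bad corner.
\end{itemize}
A vertex of $G$ is \emph{regular} if it is not in $D_x$, or if it has exactly two folds and no bad corner.

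\begin{lemma}\label{irreg}
There are at most $\beta$ irregular vertices, and they have at most $3\beta$ folds in total.
\end{lemma}
\begin{proof}
A plateau $Q$ has at most $\max\{0,\pi(Q)-2\chi(Q)\}$ bad corners away from the hubs. This is clear if $Q$ is not a disk. If it is a disk with such a corner, then $\pi(Q)\ge3$ and the corner is unique. So each irregular vertex accounts for at least one unit in the sum of Lemma~\ref{index}. Finally, the sum of $b(v)=(b(v)-2)+2$ over these vertices is at most $\beta+2\beta$.
\end{proof}

\section{Rounding the placement}\label{round}

For numbers $\xi(f)\in[-\frac12,\frac12]$, let $x+\xi$ be the placement in which each face placed at a midpoint is shifted by $\xi(f)$ along its oriented edge. The other faces do not move, and their variables are dummies. By Proposition~\ref{persist}, we want the cheapest feasible $x+\xi$ with all $\xi(f)=\pm\frac12$.

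We express this with a \emph{signed graph} $H$. Each edge $e=uu'$ has a sign $\sigma(e)=\pm1$ and a \emph{tension} $\delta_e(\xi)=\xi(u)-\sigma(e)\xi(u')$. It also has a function $\kappa_e$ of its tension, which is zero unless stated otherwise. A closed walk is \emph{even} if the product of its signs is $+1$.

We start with $H=D^*$. The dual of an edge of $D_x$ whose sides have signs $\eps,\eps'$ gets the sign $-\eps\eps'$. All other edges get the sign $+1$. The face of $D^*$ around a regular vertex $v$ is even. Indeed, if $v$ has degree $m>0$ in $D_x$, group the signs of the sides by corners: the product is $(-1)^m(-1)^{m-b(v)}=1$.

\emph{The cost.} The stretch of an edge of $D_x$ is an affine function of $\xi$. An edge inside a plateau placed at a midpoint has stretch $|\xi(f)-\xi(f')|$, and for its dual $e$ we let $\kappa_e(\omega)$ be its length times $|\omega|$. All other edges keep stretch zero.

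\emph{Feasibility.} If the trace of $x$ at $v$ lies in one closed edge of $T$, then so does that of $x+\xi$, and there is no constraint. Otherwise the trace consists of the midpoints of at least two edges at a common node $w$, and possibly $w$ itself. Call a maximal run of terms equal to the same midpoint a \emph{visit}. A visit $I$ is a fold, both sides being directed toward $w$; let $\eps_I$ be their sign. A face $f$ of $I$ moves toward $w$ by $\eps_I\xi(f)$. So the constraint at $v$ is that $\eps_I\xi(f)+\eps_{I'}\xi(f')\ge0$ for $f$ in $I$ and $f'$ in $I'$, whenever $I$ and $I'$ are visits to different midpoints.

An inequality $\pm\xi(u)\pm\xi(u')\ge0$ is represented by an edge $e=uu'$ of the appropriate sign, with $\kappa_e$ equal to $0$ on one half-line and $+\infty$ elsewhere. For each visit $I$, add a vertex $I$ inside the face of $D^*$ around $v$, and write $\eta_I=\eps_I\xi(I)$. Join it to the successive faces $f$ of the run by edges representing $\eta_I\le\eps_I\xi(f)$. These edges have sign $+1$ and cut off even triangles. It remains to require $\eta_I+\eta_{I'}\ge0$ for visits to different midpoints.
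\begin{itemize}
\item If $v$ is regular, there are exactly two visits, and we draw one edge $II'$, of sign $-\eps_I\eps_{I'}$. Each of the two walks around $v$ from $I$ to $I'$ crosses some number $j$ of edges of $D_x$, with $j-1$ passes between them. Its sign is $(-1)^j(-1)^{j-1}\eps_I\eps_{I'}=\sigma(II')$. So both new faces are even.
\item If $v$ is irregular, number the midpoints of its trace $1,2,\ldots$ and add a variable $\nu_j$ for each. For every visit $I$ to the $j$th midpoint require $\nu_j\le\eta_I$. For $j\ge2$ require also $\nu_{j-1}+\eta_I\ge0$ and $\nu_j\le\nu_{j-1}$. These are at most $3b(v)$ edges, and we do not embed them.
\end{itemize}
The new constraints imply the original ones. Conversely, if the original ones hold, we satisfy the new ones by taking for each $\eta_I$ and $\nu_j$ the minimum of its upper bounds. These values are $\pm\frac12$ if all $\xi(f)$ are.

Thus $H$ is connected and has $O(n)$ edges. By Lemma~\ref{irreg}, it consists of a cellularly embedded graph $H_0$ and at most $9\beta$ further edges. All faces of $H_0$ are even, except possibly for at most $p+\beta$ \emph{special} ones, one for each hub and each irregular vertex. For some linear function $\Lambda$, our task is to minimize
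\[\Phi(\xi)=\Lambda(\xi)+\sum_e\kappa_e(\delta_e(\xi))\]
over $\xi\in\{\pm\frac12\}^{V(H)}$.

Whenever $\xi\in[-\frac12,\frac12]^{V(H)}$ and $\Phi(\xi)$ is finite, $x+\xi$ is feasible and costs $\cost(x)+\Phi(\xi)$. As $x$ is optimal and $\Phi$ is positively homogeneous, $\Phi\ge0$ everywhere. So $0$ is a subgradient of the polyhedral convex function $\Phi$ at $0$. This means that there are numbers $w_e$ with
\[\Lambda=\sum_ew_e\delta_e\qquad\text{and}\qquad\kappa'_e(\omega):=\kappa_e(\omega)+w_e\omega\ge0\quad\text{for all }\omega.\]
We find them by linear programming. Now $\Phi(\xi)=\sum_e\kappa'_e(\delta_e(\xi))$, where each $\kappa'_e$ is nonnegative, convex, and positively homogeneous.

\begin{proposition}\label{dp}
We can minimize $\Phi$ over $\{\pm\frac12\}^{V(H)}$ in $n^{O(\beta)}(\log C)^{O(1)}$ time.
\end{proposition}
\begin{proof}
We may allow all values in $\ZZ+\frac12$. Indeed, the map $\xi\mapsto\frac12\operatorname{sign}\xi$ is odd, nondecreasing, and $1$-Lipschitz on $\ZZ+\frac12$. It therefore moves each tension toward zero without passing zero, and does not increase $\Phi$. Choose a root vertex and fix its value, trying both $\frac12$ and $-\frac12$.

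We first describe the vectors $\omega\in\ZZ^{E(H)}$ of the form $\delta(\xi)$. Along an even closed walk, the tensions telescope to zero when taken with suitable signs. So the non-special faces give equations $M\omega=0$. Since an edge has two sides, each column of the integer matrix $M$ has $\ell_1$-norm at most $2$.

Take a spanning tree $S$ of $H$ containing one of $H_0$. Take a spanning forest $F$ of the dual of $H_0$ that does not cross $S$ and has exactly one special face in each component. Let $Y$ be the set of edges neither in $S$ nor crossed by $F$. By Euler's formula, $|Y|\le g+p+10\beta$.

Each $\omega$ determines a unique $\xi^\omega$, with values in $\ZZ+\frac12$ and the fixed root value, whose tensions agree with $\omega$ on $S$. Put $\rho=\omega-\delta(\xi^\omega)$. Suppose that $M\omega=0$ and that $\rho$ vanishes on $Y$. Then $M\rho=0$, and $\rho$ is supported on the edges crossed by $F$. Removing the non-special leaves of $F$ one by one shows that $\rho=0$. Each $\rho_e$ is an affine function of $\omega$ whose coefficients are integers in $[-2,2]$. The tension vectors are thus exactly the integer solutions of
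\[M\omega=0,\qquad N\omega=q,\]
for an integer vector $q$ and an integer matrix $N$ with $|Y|$ rows and entries in $[-2,2]$.

Build a directed graph whose vertices are the pairs $(\mu,\mu')$ of integer vectors with $\|\mu\|_1\le2$ and $\|\mu'\|_\infty\le2|E(H)|$. It has $n^{O(\beta)}$ vertices. A step adds $\pm(M_e,N_e)$, formed from the columns of an edge $e$, at cost $\kappa'_e(\pm1)$. A path from $(0,0)$ to $(0,q)$ sums to a tension vector. By subadditivity of the $\kappa'_e$, the cost of this vector is at most that of the path.

Conversely, let $\omega\in\{-1,0,1\}^{E(H)}$ be an optimal tension vector. We add its nonzero entries one at a time. If the current $\mu$ is zero, we add any remaining entry. Otherwise some coordinate of $\mu$ is nonzero. Since $M\omega=0$, a remaining entry contributes with the opposite sign to that coordinate, and adding it does not increase $\|\mu\|_1$. So $\omega$ gives a path of the same cost, and a shortest path solves the problem.
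\end{proof}

We can now assemble the algorithm. For each flow of Proposition~\ref{list}, we compute a half-integral optimal placement by Proposition~\ref{half}. By Propositions \ref{persist} and~\ref{dp}, we obtain a cheapest integral feasible placement, if there is one. Lemma~\ref{paths} turns the best placement found into an optimal solution. If none is found, there is no solution. This proves Theorem~\ref{main}.

\section{Hardness for one face}\label{sechard}

Computing the stability number $\alpha$ is NP-hard for $2$-connected cubic planar graphs~\cite{Moh}. Draw such a graph inside a rectangle, with straight edges and distinct abscissas for the vertices. From each vertex, draw a vertical \emph{ray} down to the bottom side. Right next to it draw a second ray, starting slightly lower and crossing the same edges. Turn all crossings into vertices.

Each edge is subdivided an even number of times; let $J$ be the subdivided graph. Subdividing an edge twice raises $\alpha$ by one and preserves the existence of a perfect matching. So it is NP-hard to compute $\alpha(J)$, and $J$ has a perfect matching by Petersen's theorem. Every vertex of $J$ lies on exactly one ray, and adjacent vertices lie on different rays.

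On a ray, denote the vertices from the top by $u_1,\ldots,u_N$ and the foot by $u_{N+1}$. We say that $u_a$ has \emph{depth} $a$. Erase the part above $u_1$, and discard rays without vertices. Together, $J$, the rays, and the rectangle form a connected plane graph $\Pi$. We construct $G$ as follows.
\begin{itemize}
\item On the bottom side, close to each foot, put $N$ pairs of terminals nested around the foot, numbered $1,\ldots,N$ from the outside.
\item Across each edge of $J$ whose ends have depths $a$ and $b$, put $a+b-1$ edges of length zero.
\item Across each segment $u_au_{a+1}$ of a ray, put two edges of length $a$.
\item In each inner face of $\Pi$, suppose that $m$ such edge ends and terminals occur. Attach them, in their cyclic order, to $m$ radial paths crossed by $m$ concentric cycles, all of length zero.
\end{itemize}
Each of these grids realizes any non-crossing partial matching of its $m$ points by vertex-disjoint paths, by using deeper cycles for enclosing pairs. The graph $G$ is planar, and all terminals are on its outer face. Let $W$ be the sum of the depths of the vertices of $J$.

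\begin{proposition}
The optimal total length in $G$ is $W-\alpha(J)$.
\end{proposition}
\begin{proof}
Let $I$ be a stable set of $J$. Join the $a$th pair of a ray by a curve that goes up along one side of the ray and comes down along the other. It turns just above $u_a$ if $u_a\in I$, and just below $u_a$ otherwise. These curves can be drawn disjointly.

An edge of $J$ is crossed near an end $u$ of depth $a$ by $a$ curves if $u\in I$, and by $a-1$ curves otherwise. As $I$ is stable, $G$ has enough edges across it. Each segment of a ray is crossed at most twice. So the curves can be realized by vertex-disjoint paths of $G$. The $a$th curve of a ray costs $a-1$ if $u_a\in I$, and $a$ otherwise. The total is $W-|I|$.

Conversely, consider any solution. Each path bounds a closed disk together with the part of the bottom side between its terminals. For a vertex or foot $u$ of a ray, let $m(u)$ be the number of disks containing $u$ that belong to pairs of this ray, minus the number of other disks containing $u$. Then $m(u_{N+1})=N$.

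Let $uv$ be an edge of $J$, with depths $a$ and $b$. A disk contributes at most $1$ to $m(u)+m(v)$, and it contributes $1$ only if its path crosses $uv$. So $m(u)+m(v)\le a+b-1$. The integers $y(u_a)=m(u_a)-(a-1)$ therefore satisfy $y(u)+y(v)\le1$ on every edge of $J$. Hence $I=\{u\mid y(u)\ge1\}$ is stable. Summing over a perfect matching gives $\sum_uy(u)\le|I|\le\alpha(J)$.

Similarly, at least $m(u_{a+1})-m(u_a)$ paths cross the segment $u_au_{a+1}$. The length spent across one ray is thus at least
\[\sum_{a=1}^Na\bigl(m(u_{a+1})-m(u_a)\bigr)=N^2-\sum_{a=1}^Nm(u_a)=\sum_{a=1}^N\bigl(a-y(u_a)\bigr).\]
Summing over the rays gives at least $W-\alpha(J)$.
\end{proof}

The lengths are polynomially bounded, so we can replace each edge $e$ by a path of $n\lambda(e)+1$ unit edges. This proves Theorem~\ref{hard}.

\section{Two faces in a directed graph}\label{secdir}

Here flows are ordinary network flows, and $s$ and $t$ are the two terminal faces. In \cite[Sections 2, 3, and 6]{CS}, the problem is reduced in linear time to the following one, in a connected plane digraph of complexity $O(n)$ with unit capacities. The \emph{winding number} of a flow is its net value across a fixed dual path from $s$ to $t$. First compute a cheapest integer flow $x_0$ of value $k$ from the $s_i$ to the $t_i$. Then, for at most two given integers $j$ with $|j|<k$, find a cheapest integer flow of value $k$ whose winding number exceeds that of $x_0$ by $j$.

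Instead of changing the winding number one unit at a time, we impose it directly. Every integer flow of value $k$ differs from $x_0$ by a circulation. So it has the form
\[x(a)=x_0(a)+\zeta(\mathrm{right}(a))-\zeta(\mathrm{left}(a))\]
for an integer function $\zeta$ on the faces, and its winding number exceeds that of $x_0$ by $\zeta(s)-\zeta(t)$. The conditions $0\le x(a)\le1$ and $\zeta(s)-\zeta(t)=j$ are $O(n)$ difference constraints, and the cost is affine in $\zeta$.

This linear program is feasible exactly when its constraint graph has no negative circuit. Its dual is a minimum-cost flow problem with $O(n)$ arcs and polynomially bounded integer data. An optimal integer $\zeta$ is given by shortest path distances in the residual graph of an optimal dual flow. With such data, a minimum-cost flow can be computed in $n^{1+o(1)}$ time~\cite{vdB}, and shortest paths or a negative circuit in near-linear expected time~\cite{BNW}. We need a constant number of these computations, including the one for $x_0$. This proves Theorem~\ref{dir}.

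\section*{Conclusion}

In undirected graphs, shortest vertex-disjoint paths can be found in polynomial time as soon as the genus, the number of terminal faces, and the number of consecutive pairs are bounded. Without the last bound, one planar face is enough for NP-hardness.

The main question left open is whether Theorem~\ref{main} holds for directed graphs. The enumeration of Section~\ref{flows} and the linear program of Section~\ref{relax} can accommodate directions. Lemma~\ref{center} cannot, because replacing subtrees by their centers may make a path traverse an arc backward. We also do not know whether the planar problem is fixed-parameter tractable in $k$, or in $p+\ell$.

\begin{thebibliography}{99}\small
\bibitem{BNW} A. Bernstein, D. Nanongkai, and C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. \emph{FOCS}, 2022.
\bibitem{BH} A. Bj\"orklund and T. Husfeldt. Shortest two disjoint paths in polynomial time. \emph{SIAM J. Comput.} 48, 2019.
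\bibitem{BNZ} G. Borradaile, A. Nayyeri, and F. Zafarani. Towards single face shortest vertex-disjoint paths in undirected planar graphs. \emph{ESA}, 2015.
\bibitem{vdB} J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, and A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. \emph{FOCS}, 2023.
\bibitem{CD} S. Chakraborty and S. Datta. A parallel algorithm for the odd two-face shortest $k$-disjoint path problem. arXiv:2503.16336.
\bibitem{CS} \'E. Colin de Verdi\`ere and A. Schrijver. Shortest vertex-disjoint two-face paths in planar graphs. \emph{STACS}, 2008; arXiv:0802.2845.
\bibitem{CFHJW} M. Conforti, S. Fiorini, T. Huynh, G. Joret, and S. Weltge. The stable set problem in graphs with bounded genus and bounded odd cycle packing number. \emph{SODA}, 2020.
\bibitem{DIKM} S. Datta, S. Iyer, R. Kulkarni, and A. Mukherjee. Shortest $k$-disjoint paths via determinants. \emph{FSTTCS}, 2018.
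\bibitem{FKM} S. Fiorini, S. Kober, and C. McFarland. Odd faces as a parameter for maximum independent set in embedded graphs. arXiv:2611.21256.
\bibitem{Hir} H. Hirai. L-extendable functions and a proximity scaling algorithm for minimum cost multiflow problem. \emph{Discrete Optim.} 18, 2015.
\bibitem{KS} Y. Kobayashi and C. Sommer. On shortest disjoint paths in planar graphs. \emph{Discrete Optim.} 7, 2010.
\bibitem{KT} Y. Kobayashi and T. Terao. One-face shortest disjoint paths with a deviation terminal. \emph{ISAAC}, 2022.
\bibitem{Moh} B. Mohar. Face covers and the genus problem for apex graphs. \emph{J. Combin. Theory Ser. B} 82, 2001.
\bibitem{MSW} S. Morell, I. Seidel, and S. Weltge. Minimum-cost integer circulations in given homology classes. arXiv:1911.10912.
\bibitem{NT} G. L. Nemhauser and L. E. Trotter. Vertex packings: structural properties and algorithms. \emph{Math. Programming} 8, 1975.
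\bibitem{PSW} M. Pilipczuk, G. Stamoulis, and M. W{\l}odarczyk. Planar disjoint shortest paths is fixed-parameter tractable. arXiv:2505.03353.
\bibitem{RS} N. Robertson and P. D. Seymour. Graph minors XIII: the disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63, 1995.
\bibitem{Sch} A. Schrijver. Finding $k$ disjoint paths in a directed planar graph. \emph{SIAM J. Comput.} 23, 1994.
\end{thebibliography}
\end{document}
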